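\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\ee}{\mathfrak e}
\newcommand{\mm}{\mathsf m}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}

\title[De Giorgi's conjecture for cooperative systems]{Geometric inequalities and De Giorgi's conjecture\\ for cooperative elliptic systems}
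\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of De Giorgi, and its version for stable solutions, for cooperative gradient systems $\Delta u=\nabla F(u)$ with a bistable potential and any number of components. Stable solutions in $\R^n$ are one-dimensional if $n\le7$, and monotone solutions if $n\le8$. No energy bound and no limit at infinity is assumed, and both dimensions are sharp. The proof combines a Poincar\'e type formula on a level set with a differential inequality for the radii of the balls inscribed on its two sides. The result covers the two-component Gross--Pitaevskii system.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the one-dimensional symmetry of entire solutions $u=(u_1,\dots,u_N)$ of
\begin{equation}\label{system}
\Delta u_i=F_i(u)\quad\text{in }\R^n,\qquad i=1,\dots,N,
\end{equation}
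where subscripts of $F$ denote partial derivatives.

In \cite{Di}, the geometric Poincar\'e formula of \c{}Sternberg and Zumbrun \cite{SZ} was extended to systems of two equations. It was used there to show that, under a sign condition on $F_{12}$, monotone solutions with bounded gradient in $\R^2$ are one-dimensional. Fazly and Ghoussoub \cite{FG} treated orientable systems with any number of components. They proved the symmetry of bounded stable solutions in $\R^2$ and of bounded monotone solutions in $\R^3$, and conjectured, after De Giorgi, that the latter holds up to dimension $8$. For two-component Bose--Einstein condensates, symmetry was obtained in \cite{FSS} under uniform limits at infinity, and in \cite{WZ} for monotone solutions in $\R^3$ of a model with Rabi coupling.

Much more is known for the Allen--Cahn equation $\Delta u=u^3-u$. De Giorgi's conjecture was proved for $n=2,3$ in \cite{GG,AC}, and for $n\le8$ under a limit assumption in \cite{Sa}. Stable solutions in $\R^3$ were recently classified in \cite{CFFFS,L1}. Stable solutions for $n\le7$ and monotone solutions for $n\le8$ were then classified in \cite{OA}, for the quartic potential. General scalar double wells are treated in \cite{L2}, for $n\le7$, when the energy in $B_R$ is $O(R^{n-1})$. These recent works rely on Modica's gradient estimate and its consequences, which are not available for systems.

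Here we obtain the full range of dimensions for systems. Inequalities between vectors are meant componentwise. Let $a_-<a_+$ be two points of $\R^N$, and let $F$ be smooth near the box $Q=\{a_-\le p\le a_+\}$. We require $F$ to be cooperative and bistable:
\begin{itemize}
\item[(F1)] $F_{ij}\le0$ in $Q$ for $i\ne j$, and the pairs $(i,j)$ such that $F_{ij}<0$ in the interior of $Q$ form a connected graph on $\{1,\dots,N\}$.
\item[(F2)] $F>0$ in $Q\setminus\{a_\pm\}$, while $F(a_\pm)=0$, $\nabla F(a_\pm)=0$ and $D^2F(a_\pm)$ is positive definite.
\item[(F3)] At every other critical point of $F$ in $Q$, the Hessian has a negative eigenvalue.
\end{itemize}

\begin{defn}
A solution $u$ of \eqref{system} is \emph{monotone} if $\partial_nu_i>0$ for every $i$.
\end{defn}

\begin{defn}
A solution $u$ of \eqref{system} is \emph{stable} if, for every $\psi\in C_c^\infty(\R^n;\R^N)$,
\[
\cQ(\psi):=\int_{\R^n}|\nabla\psi|^2+D^2F(u)\psi\cdot\psi\ \ge0 .
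\]
\end{defn}

We will see that there is at most one solution of $g''=\nabla F(g)$ with $g'>0$ and $g(\pm\infty)=a_\pm$, up to translation. Our results are the following.

\begin{theorem}\label{Tstable}
Assume (F1)--(F3), and let $u:\R^n\to Q$ be a stable solution of \eqref{system} with $n\le7$. Then either $u\equiv a_-$, or $u\equiv a_+$, or $u(x)=g(e\cdot x+c)$ for some $e\in S^{n-1}$ and $c\in\R$.
\end{theorem}

\begin{theorem}\label{Tmon}
Assume (F1)--(F3), and let $u:\R^n\to Q$ be a monotone solution of \eqref{system} with $n\le8$. Then $u(x)=g(e\cdot x+c)$ for some $e\in S^{n-1}$ and $c\in\R$.
\end{theorem}

\begin{rem}
Both dimensions are optimal, by \cite{PW} and \cite{DKW}. The sign conditions used for monotone solutions in \cite{Di,FG} reduce to $F_{ij}\le0$ after changing the sign of some components. Thus Theorem \ref{Tmon} proves the conjecture of \cite{FG} for bistable potentials. Potentials with further stable phases, and quasilinear operators, are not considered here. For $N=1$, Theorem \ref{Tstable} removes the energy bound from the classification in \cite{L2}, and extends that of \cite{OA} beyond the quartic potential.
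\end{rem}

Apart from classical elliptic theory and geometric measure theory, we use the stable Bernstein theorem. The case $n=7$ is the recent preprint \cite{HLW}. For $n\le 6$ see \cite{FS,CL,CLMS,Ma}.

\begin{thmB}
For $3\le n\le7$, every complete, connected, two-sided, stable minimal hypersurface immersed in $\R^n$ is a hyperplane.
\end{thmB}

Let us describe the proof of Theorem \ref{Tstable}. Away from a bad set $\cB$, a level set $\Gamma$ of $u_1$ consists of almost minimal sheets, which attract each other. We have no bound on their number. We first show that the part of $\Gamma$ where the sheets are at distance about $r$ can be cut at a cost of at most $Cr^4$ per unit of bad set. Next, let $r_+$ and $r_-$ be the radii of the balls inscribed on the two sides of $\Gamma$ at a point. Up to errors, the function $\rho=(r_+^{-1}+r_-^{-1})^{-1}$ satisfies
\[
\Delta_\Gamma\rho\le|A|^2\rho,
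\]
where $A$ is the second fundamental form. This allows us to test stability with $\rho^{-q}$ for any $q<1+\sqrt2$. For $q=9/4$ the weight $r^{-9/2}$ beats the cost $r^4$, and this forces $\cB$ to be empty.

Several ideas come from earlier work. Using a penalized inscribed radius together with stability is an idea of \cite{OA}. The computation for a single inscribed ball goes back to Andrews \cite{An} and Brendle \cite{Br}; the exponent $1+\sqrt2$ appears when the two sides are added. The bad set and the reduction of stability to a level set follow the strategy of \cite{WW,CFFFS}. The integral estimate of Section \ref{sec:inter} is modelled on \cite{Fa2}, and the flatness result of Section \ref{sec:flat} is in the spirit of \cite{Sa,Wa}. Since those papers treat scalar equations, we prove what we need.

Section \ref{sec:useful} contains preliminary facts. The level set is analysed in Section \ref{sec:level}, and Section \ref{sec:stable} gives the Poincar\'e type formula on it. Section \ref{sec:inter} estimates the interaction between sheets, and Section \ref{sec:flat} deals with flat solutions. The inequality for inscribed balls is proved in Section \ref{sec:balls}. Theorems \ref{Tstable} and \ref{Tmon} are proved in Sections \ref{sec:proof} and \ref{sec:mon}, and are applied to condensates in Section \ref{sec:appl}.

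\section{Some useful results}\label{sec:useful}

From now on $u:\R^n\to Q$ is a stable solution and $m=n-1$. Adding variables, we may assume $n\ge3$. All derivatives of $u$ are bounded, and limits of translates of $u$ are stable solutions. By (F1), $F_i\le0$ on the face $\{p_i=(a_-)_i\}$ of $Q$ and $F_i\ge0$ on the opposite face. So, by the strong maximum principle, a nonconstant component $u_i$ never takes the values $(a_\pm)_i$.

We normalize $(a_-)_1<0<(a_+)_1$. We fix small open balls centred at $a_\pm$ in which $D^2F\ge c>0$ and $p_1\ne0$, and say that their points are \emph{near} $a_\pm$. Let $\cT$ be the set where $u$ is near neither of $a_\pm$. The maximum principle gives
\begin{equation}\label{decay}
\min_\pm|u-a_\pm|+|\nabla u|\le Ce^{-c\dist(\cdot,\cT)} .
\end{equation}
Put $w_i=|\nabla u_i|$, $\nu_i=\nabla u_i/w_i$ and, omitting the terms with $w_i=0$,
\[
\cK=\sum_iw_i^2|\nabla\nu_i|^2+\frac12\sum_{i\ne j}|F_{ij}(u)|\,w_iw_j|\nu_i-\nu_j|^2 .
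\]
The next identity is the formula of \cite{SZ,Di,FG}.

\begin{lemma}
For every compactly supported Lipschitz function $\varphi$,
\begin{equation}\label{SZ}
\cQ(\varphi w)=\int|\nabla u|^2|\nabla\varphi|^2-\int\cK\varphi^2 .
\end{equation}
In particular, on every ball,
\begin{equation}\label{SZ2}
\int_{B_r}\cK\le Cr^{-2}\int_{B_{3r/2}}|\nabla u|^2\le Cr^{n-2}.
\end{equation}
\end{lemma}

\begin{proof}
Each $\partial_lu$ solves the linearized system, so $\sum_l\cQ(\varphi\,\partial_lu)=\int|\nabla u|^2|\nabla\varphi|^2$. Expanding the squares gives $\sum_l\cQ(\varphi\,\partial_lu)-\cQ(\varphi w)=\int\cK\varphi^2$.
\end{proof}

We next adapt the sliding method of \cite{BHM,Fa1}.

\begin{lemma}\label{slide}
Suppose that every line parallel to $e$ meets $\cT$, and that $u(y\pm te)\to a_\pm$ as $t\to\infty$, uniformly for $y\in\cT$. Then $\partial_eu\ge0$.
\end{lemma}

\begin{proof}
Let $v$ be another solution with values in $Q$. By (F1), where $u_i>v_i$ the function $\Delta(u_i-v_i)$ is at least $F_i(u)-F_i(u\wedge v)$, and also at least $F_i(u\vee v)-F_i(v)$. Hence $\Delta|(u-v)^+|^2\ge c|(u-v)^+|^2$ wherever $u$ is near $a_-$ or $v$ is near $a_+$. If $u\le v$ at all other points, it follows that $u\le v$ everywhere.

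Consequently $u\le u(\cdot+te)$ for all large $t$. Let $t_*\ge0$ be the least number such that this holds for all $t\ge t_*$, and suppose $t_*>0$. Then there are an index $i$, numbers $t_k\uparrow t_*$ and points $x_k$ with $u_i(x_k)>u_i(x_k+t_ke)$, such that $u(x_k)$ is not near $a_-$ and $u(x_k+t_ke)$ is not near $a_+$. A limit $\tilde u$ of $u(x_k+\cdot)$ satisfies $\tilde u(\pm te)\to a_\pm$. But $\tilde u_i\equiv\tilde u_i(\cdot+t_*e)$ by the strong maximum principle, a contradiction.
\end{proof}

The same argument, applied to two increasing profiles from $a_-$ to $a_+$, orders them with one component in common. By the connectedness in (F1) they then coincide. So $g$ is unique once we impose $g_1(0)=0$. Let $\cP$ consist of the constants $a_\pm$ and the \emph{planar} solutions $g(e\cdot x+c)$.

\begin{lemma}\label{Kzero}
If $\cK\equiv0$, then $u\in\cP$.
\end{lemma}

\begin{proof}
By \cite[Lemma 5.5]{Di}, each component depends on one variable. Let $u_j$ be nonconstant and depend on $e\cdot x$. Let $\bar w$ be obtained from $w$ by replacing with zero the entries of the components that are not functions of $e\cdot x$. Since $\cK=0$, we have $\Delta\bar w_i=\sum_lF_{il}(u)\bar w_l$ where $\bar w_i>0$.

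Suppose that $\bar w_j$ vanishes somewhere. By Hopf's lemma it has a corner along a hyperplane. Take a bump $\psi(e\cdot x)\ge0$ at this corner, placed in the $j$-th entry, and a cutoff $\varphi$ at scale $R$. Then
\[
\cQ(\varphi\bar w+\theta\varphi\psi)\le CR^{n-2}-c\theta R^{n-1}+C\theta^2R^{n-1},
\]
which is negative for $\theta$ small and $R$ large. So nonconstant components are strictly monotone.

The two limits of $u$ along a generic direction are therefore stable constants, and by (F3) they belong to $\{a_\pm\}$. If $u$ is not constant, they are distinct. Then all components are nonconstant, and $\cK=0$ together with (F1) shows that all the $\nu_i$ coincide.
\end{proof}

We say that $x$ is \emph{$T$-good} if $u$ is within $1/T$ of an element of $\cP$ in $C^2(B_T(x))$.

\begin{corollary}\label{good}
For every $T$ there is $C_T$ such that:
\begin{itemize}
\item[(a)] if $x$ is not $T$-good, then $\int_{B_{C_T}(x)}\cK\ge1/C_T$;
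\item[(b)] every point of $\cT$ is within distance $C_T$ of a $T$-good point of $\cT$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows from Lemma \ref{Kzero} by compactness. For (b), let $y\in\cT$ and $E(r)=\int_{B_r(y)}|\nabla u|^2$. If $r$ is large and $\cT\cap B_{2r}(y)$ has no $T$-good point, then (a), \eqref{decay} and \eqref{SZ2} give $c\le E(r)\le C(r^{-2}E(3r)+e^{-cr})$, with constants depending on $T$. So $E(3r)\ge3^{n+1}E(r)$. Since $E(r)\le Cr^n$, this can be iterated only a bounded number of times.
\end{proof}

We assume from now on that $u$ is not constant. Then $\cT\ne\varnothing$, and $g$ exists by (b). Let $\sigma=\int_\R|g'|^2$, and let $\lambda_\pm^2$, with $\lambda_\pm>0$, be the least eigenvalue of $D^2F(a_\pm)$.

\begin{lemma}\label{profile}
The operator $-\partial_t^2+D^2F(g)$ is coercive on the orthogonal complement of $g'$ in $L^2$. Moreover, there are nonzero eigenvectors $v_\pm$ of $D^2F(a_\pm)$, with eigenvalues $\lambda_\pm^2$, such that
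\[
g(\pm t)=a_\pm\mp(v_\pm+o(1))e^{-\lambda_\pm t}\quad\text{as }t\to\infty,
\]
and this expansion may be differentiated.
\end{lemma}

\begin{proof}
On $\psi_i=g_i'\theta_i$ the quadratic form equals $\int\sum g_i'^2\theta_i'^2+\frac12\sum_{i\ne j}|F_{ij}|g_i'g_j'(\theta_i-\theta_j)^2$. So the kernel is spanned by $g'$, and the essential spectrum is positive by (F2).

The expansion is standard at a hyperbolic equilibrium, except that $v_\pm$ might vanish. Let $p\ge0$ be a Perron--Frobenius eigenvector for $\lambda_+^2$, and $z=p\cdot g'>0$. Dropping the nonpositive terms $p_iF_{ij}(g)g_j'$ with $p_j=0$, we get $z''\le(\lambda_+^2+Ce^{-ct})z$. Hence $z\ge ce^{-\lambda_+t}$ and $v_+\ne0$. The case of $v_-$ is the same.
\end{proof}

The last lemma uses the barriers of Fife and McLeod \cite{FM}. It says that each phase is almost mean convex, however irregular $\cT$ may be. Let $\cT_+$ be the set where $u$ is not near $a_+$.

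\begin{lemma}\label{barrier}
For small $\epsilon>0$ let $L=C|\log\epsilon|$. There is a continuous function $\tau:\R^n\to[-L,+\infty]$, with $\tau\le C$ on $\cT_+$ and $\tau=+\infty$ where $\dist(\cdot,\cT_+)\ge L$, which has the following property.

Let $\mathfrak s$ be smooth near $y$ with $|\nabla\mathfrak s|=1$, and let $\tau-\mathfrak s$ have a finite local minimum at $y$. Then, for some $i$, we have $\nabla u_i(y)\ne0$ and $\nu_i(y)=\nabla\mathfrak s(y)$, the inequality $\tau\le\tau(y)$ holds on $\{u_i=u_i(y)\}$, and
\[
\Delta\mathfrak s(y)\le\Div\nu_i(y)\le C\epsilon .
\]
If $\Div\nu_i(y)>0$, then $|\tau(y)|+\dist(y,\cT)\le C$. The symmetric statement holds for $a_-$.
\end{lemma}

\begin{proof}
Let $p:\R\to(0,\infty)^N$ be smooth and equal to $D^2F(a_\pm)^{-1}(1,\dots,1)$ for $\pm t\ge1$. These vectors are positive by (F1) and (F2). Put $G=g-\epsilon p$, so that $G'>0$, and let $\tau(y)=\sup\{t:u(y)\ge G(t)\}$. The bounds on $\tau$ follow from \eqref{decay}. By (F1), whenever $G_i(t)\ge(a_-)_i$,
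\[
G_i''-F_i(G\vee a_-)\ge\epsilon\,(D^2F(g)p-p'')_i-C\epsilon^2 .
\]
The right-hand side is at least $-C\epsilon$, and it is positive for $|t|\ge C$.

Let $z=\tau(y)$ and choose $i$ with $u_i(y)=G_i(z)$. Then $G_i(\mathfrak s-\mathfrak s(y)+z)$ touches $u_i$ from below at $y$. Comparing first and second derivatives, we get $\nabla u_i=G_i'\nabla\mathfrak s$ and
\[
\Delta\mathfrak s\le\Div\nu_i\le\frac{F_i(u)-G_i''(z)}{G_i'(z)}\le\frac{F_i(G(z)\vee a_-)-G_i''(z)}{G_i'(z)} .
\]
Finally, if $|z|\le C$, then $\dist(y,\cT)\le C$ by \eqref{decay}.
\end{proof}

\section{Level set analysis}\label{sec:level}

Let $\Gamma=\{u_1=0\}$. Fix a large $T_1$ and call \emph{bad} the points which are not $T_1$-good. Near its other points $\Gamma$ is smooth, with uniform bounds. There we set $\nu=\nu_1$, $A=-\nabla\nu$ and $H=\operatorname{tr}A$, and we have $|A|\le1$. We define the \emph{regularity scale}
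\[
D(x)=\inf\Big(\{|x-y|+1:\ y\text{ bad}\}\cup\{|x-y|+|A(y)|^{-1}:\ y\in\Gamma\text{ not bad}\}\Big),
\qquad\ee=\exp(-D^{1/4}).
\]
Either $D\equiv\infty$ or $D$ is $1$-Lipschitz. Moreover $\dist(\cdot,\cT)\ge\min\{\dist(\cdot,\Gamma),D\}-C$.

\begin{lemma}\label{far}
If $D(x_k)\to\infty$, every limit of $u(x_k+\cdot)$ belongs to $\cP$. Moreover, for all $T,r\ge1$ and all compactly supported Lipschitz functions $\zeta$,
\begin{gather}
\int_{\{D\le T\}}\ee\,\zeta^2\le C\int_{\{D\le T+C\}}\cK\zeta^2+C\Lip(\zeta)^2\,\big|\{D\le T\}\cap\operatorname{supp}\zeta\big|,\label{e1}\\
\int_{B_r}\ee\le C\int_{B_{2r}}\cK+C .\label{e2}
\end{gather}
\end{lemma}

\begin{proof}
In the limit, $\Gamma$ is a union of parallel hyperplanes, and $\cT$ lies within bounded distance of it. If there are two hyperplanes, Corollary \ref{good}(a) gives $\int_{B_r}\cK\ge cr^{n-1}$, against \eqref{SZ2}. If there is exactly one, Lemma \ref{slide} applies to an open hemisphere of directions, so the limit is planar. If there is none, the limit is constant.

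Given $x$, there is $y$ with $|x-y|+D(y)\le D(x)+1$ which is either bad or satisfies $|A(y)|\ge1/(2D(x))$. In both cases $\int_{B_C(y)}\cK\ge cD(x)^{-n-2}$. Hence $\ee(x)\le C\int_{B_C(y)}(1+|x-x'|)^{-n-1}\cK(x')\,dx'$. Integration in $x$ gives \eqref{e1}, and also \eqref{e2}, since the points with $D\ge r/2$ contribute at most $C$.
\end{proof}

In particular $u\in\cP$ if $D\equiv\infty$, so we assume that $D$ is finite. In this section $o(1)$ refers to $D\to\infty$.

Let $y\in\Gamma$ with $D=D(y)$ larger than a constant $D_0$. In $B_{cD}(y)$, the set $\Gamma$ consists of disjoint \emph{sheets} with $|A|\le2/D$. Let $\Gamma_y$ be the part in $B_{\sqrt D}(y)$ of the sheet through $y$. Let $t$ be the signed distance from this sheet, positive on the side of $\nu$, so that $\Delta t=-H-t|A|^2(1+O(|t|/D))$. The widths of the two adjacent \emph{gaps} are
\[
h_\pm(y)=2\sup\{r:\ \dist(y\pm r\nu,\Gamma)=r\}.
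\]
By Lemma \ref{far}, $h_\pm\to\infty$ as $D\to\infty$.

If $h=h_\pm\le cD$, the point $y\pm\frac12h\nu$ has a second nearest point $y^\pm$, on the next sheet. Such midpoints form smooth hypersurfaces $M_\pm$. Since the two sheets are disjoint, the angle between them and $|\nabla h|$ are $O(\sqrt{h/D})$. The correspondences between $y$, the midpoint and $y^\pm$ are bi-Lipschitz with constant $1+O(h/D)$. We put
\[
J_\pm=\frac{4\lambda_\pm^3|v_\pm|^2}{\sigma}\,e^{-\lambda_\pm h_\pm}\quad\text{if }h_\pm\le D^{1/3},\qquad J_\pm=0\quad\text{otherwise},
\]
and, for a small fixed $\varpi>0$,
\[
S(y)=\int_{\{\dist(x,\Gamma_y)<1\}}e^{-\varpi|x-y|}\cK(x)\,dx+J_+(y)+J_-(y)+\ee(y).
\]
For a large fixed $T_0$, let also $\cM(y)=|A|^2+|H|+\sup_{|r|\le T_0}|u(y+r\nu)-g(r)|$. Both $S$ and $\cM$ are $o(1)$.

\begin{lemma}\label{gap}
Let $y_0\in\Gamma$, $D=D(y_0)$, $h_+(y_0)\le10D^{1/3}$ and $\lambda=\lambda_+$. Let $t'$ be the distance from the next sheet, and let $\psi=u-g(t)-g(t')+a_+$. In the part of the gap lying in $B_{\sqrt D/20}(y_0)$,
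\begin{equation}\label{gap1}
|\psi|\le o(1)\,(e^{-\lambda t}+e^{-\lambda t'}).
\end{equation}
If $\cM+J_++\ee\le\kappa e^{\varpi|y-y_0|}$ on $\Gamma_{y_0}\cap B_{\sqrt D/8}(y_0)$ for some number $\kappa$, then also
\begin{equation}\label{gap2}
|\psi|\le o(1)\,e^{-\lambda t'}+C\kappa e^{\varpi|x'|},
\end{equation}
where $x'$ is the component of $x-y_0$ tangent to $\Gamma$ at $y_0$. The same holds on the other side.
\end{lemma}

\begin{proof}
Let $\ell=D^{1/3}$. In $B_{\sqrt D}(y_0)$ the gap has width at most $C\ell$. For small $\gamma>0$ put
\[
q=e^{-\gamma t}+e^{-\gamma t'}+\ell^{-1},\qquad E=e^{-\lambda t}\big(3-e^{-\gamma t}+e^{-\gamma t'}+t/\ell\big),
\]
and define $E'$ by exchanging $t$ and $t'$. We have $\nabla t\cdot\nabla t'=-1+o(1)$ and $|\Delta t|+|\Delta t'|\le C/D$. Hence $\Delta E\le(\lambda^2-2cq)E$, and likewise for $E'$. By \eqref{decay}, if $T_0$ is large then in $\{t,t'>T_0\}$
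\[
\Delta|\psi|\ge(\lambda^2-cq)|\psi|-C\big(e^{-\lambda(t+t')}+e^{-\lambda t}|\Delta t|+e^{-\lambda t'}|\Delta t'|\big).
\]
The last bracket is $o(q)(E+E')$, and $\psi=o(1)$ where $t=T_0$ or $t'=T_0$, by Lemma \ref{far}. The lateral boundary contributes $O(e^{-c\sqrt D})$. So the maximum principle gives \eqref{gap1}.

Under the additional assumption, the first two terms of the bracket, and $|\psi|$ on $\{t=T_0\}$, are at most $C\kappa e^{\varpi|x'|}$. Comparison with $o(1)E'+C\kappa\exp(\varpi\sqrt{1+|x'|^2})$ gives \eqref{gap2}.
\end{proof}

If instead $h_+(y_0)>10\ell$, the same comparison gives $|u-g(t)|\le C\kappa e^{\varpi|x'|}$ for $0<t<\ell$, because $e^{-c\ell}=o(\ee)$.

\begin{prop}\label{linear}
Let $y\in\Gamma$.
\begin{itemize}
\item[(a)] For every $T$, if $D(y)$ is large, then at $y$
\[
|A|^2+|H|+|\nabla H|+\|u-g(t)\|_{C^2(B_T(y))}\le C_TS,\qquad S\le C(D^{-2}+J_++J_-).
\]
\item[(b)] For every $\eps>0$ there is $T$ such that, if $D(y)\ge T^2$, then at $y$
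\[
\Big|H+\frac{J_+}{2\lambda_+}-\frac{J_-}{2\lambda_-}\Big|\le\eps S+T\int_{\Gamma_y\cap B_T(y)}|A|^2 .
\]
\item[(c)] If $\min\{D,h_+,h_-\}(y)\ge r$, then $|\nabla H(y)|=o(r^{-2})$ as $r\to\infty$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: estimates at unit scale.} Suppose that $|u-g(t)|+|H|+|A|^2\le\kappa$ in $B_{2T}(y)$. Write the sheet as a graph $x_n=f(x')$ over its tangent plane, and let $f_0$ be harmonic in the disc of radius $3T/2$, with the boundary values of $f$. Then $f-f_0=O(\kappa)$, and $g(x_n-f_0)$ solves \eqref{system} up to an error which is $O(\kappa)$ in every interior $C^j$ norm. Hence $u-g(x_n-f_0)$ is $O(\kappa)$ in $C^j(B_T(y))$. By the implicit function theorem, so are $f-f_0$, $H$ and $u-g(t)$. It follows that $A=O(\sqrt\kappa)$ in $C^j$, and that
\begin{equation}\label{KA}
\sqrt\cK=|g'(t)|\,|A|+O(\kappa)\quad\text{in }B_T(y).
\end{equation}

\emph{Step 2: the limit problem.} Let $D(y_k)\to\infty$ and $\kappa_k\to0$. Suppose that $\cM+J_++J_-+\ee\le C\kappa_ke^{\varpi|y-y_k|}$ on $\Gamma_{y_k}\cap B_{\sqrt D/8}(y_k)$. By Lemma \ref{gap} and Step 1, along a subsequence and after rigid motions,
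\[
\kappa_k^{-1}\big(u-g(t),\ H,\ |A|^2,\ e^{-\lambda_\pm h_\pm(y_k)}\big)\longrightarrow(\psi,\ \bar H,\ \mathfrak a,\ j_\pm)
\]
locally smoothly. The limit satisfies
\begin{equation}\label{limit}
\Delta\psi-D^2F(g)\psi=\big(\bar H(x')+\mathfrak a(x')t\big)g'(t),\qquad\psi_1(x',0)=0,
\end{equation}
and $|\psi\pm j_\pm v_\pm e^{\lambda_\pm|t|}|\le Ce^{\varpi|x'|}$ for $\pm t>0$.

If $\mathfrak a=0$ and $j_\pm=0$, then $\psi=0$ and $\bar H=0$. Indeed, $\psi$ then decays exponentially in $t$, by the maximum principle. Let $z(x')$ be the squared $L^2(dt)$ norm of its component orthogonal to $g'$. By Lemma \ref{profile} we have $\Delta z\ge cz$, so $z=0$ if $\varpi$ is small. The condition $\psi_1(x',0)=0$ removes the remaining component.

If $\mathfrak a$ is constant, we apply this to the differences of translates in $x'$. We find that $\psi$ and $\bar H$ do not depend on $x'$. If $\mathfrak a=0$, multiplying \eqref{limit} by $g'$ and integrating then gives
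\begin{equation}\label{force}
\sigma\bar H=\big[g'\cdot\psi'-g''\cdot\psi\big]_{-\infty}^{+\infty}=-2\lambda_+^2|v_+|^2j_++2\lambda_-^2|v_-|^2j_- .
\end{equation}

\emph{Step 3: conclusion.} Suppose that $\cM(z_k)/S(z_k)\to\infty$ with $D(z_k)\to\infty$. Let $y_k$ maximize $e^{-\varpi|y-z_k|}\cM(y)$ on $\Gamma_{z_k}$. Since $S\ge\ee$, we have $|y_k-z_k|\le CD^{1/4}$. Since $\nabla h_\pm=o(1)$, we have $S(y)\le Ce^{\varpi|y-z_k|}S(z_k)$. So Step 2 applies with $\kappa_k=\cM(y_k)$, and $S(y_k)=o(\kappa_k)$. By \eqref{KA}, $\mathfrak a=0$ and $j_\pm=0$. The limit therefore vanishes, which contradicts the choice of $\kappa_k$.

Thus $\cM\le CS$. The same argument gives $\cM\le C(D^{-2}+J_++J_-)$. Lemma \ref{gap} and Step 1 now yield (a).

If (b) fails at $y_k$ with $T=k$, take $\kappa_k=S(y_k)$. By (a) we have $\mathfrak a=0$, and \eqref{force} is contradicted.

In (c), part (a) gives $|H|+|\nabla H|\le Cr^{-2}$ on the sheet within distance $cr$ of $y$. By Schauder estimates $[A]_{C^{1/2}}\le Cr^{-3/2}$. So, with $\kappa_k=r_k^{-2}$, the limit $\mathfrak a$ is constant, and $\nabla\bar H=0$.
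\end{proof}

\section{A Poincar\'e type formula on the level set}\label{sec:stable}

We now show that stability holds sheet by sheet. Integrals over $\Gamma$ are taken on $\Gamma\cap\{D>D_0\}$. We introduce the measure
\[
d\mm=S\,d\mathcal H^m|_{\Gamma\cap\{D>D_0\}}+\mathbf 1_{\{D\le2D_0\}}\,dx .
\]

\begin{theorem}\label{poinc}
For every $\eps>0$ there are $D_\eps\ge D_0$ and $C_\eps$ with the following property. Let $D_*\ge4D_\eps$, $R\ge4D_*$ and $D(x_0)\le R^2/4$. Let $\zeta:\R^n\to[0,1]$ be Lipschitz. Let $\xi:\Gamma\cup\{D\le2D_*\}\to[0,1]$ be Lipschitz along the sheets and equal to $\zeta$ on $\{D\le2D_*\}$. Suppose that both vanish outside $B_{3R}(x_0)$, and put
\[
\cD=\int_\Gamma|\nabla\xi|^2,\qquad
\cE=\Lip(\zeta)^2\big|B_{4R}(x_0)\cap\{D\le3D_*\}\big|+\int_{B_{4R}(x_0)\cap\{D>D_*/2\}}\ee .
\]
Then, with $\xi^\pm(y)=\xi(y^\pm)$ and with $C$ independent of $\eps$,
\begin{gather}
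\int_{\Gamma\cap\{D>D_*\}}\Big(|A|^2\xi^2+\frac14\sum_\pm J_\pm(\xi+\xi^\pm)^2\Big)\le(1+\eps)\cD+C_\eps\cE,\label{P1}\\
\int\xi^2\,d\mm\le C(\cD+\cE).\label{P2}
\end{gather}
\end{theorem}

\begin{proof}
Fix a small $\theta>0$. Here $o(1)$ refers to $D_\eps\to\infty$ with $\theta$ fixed. Let $\pi$ be a nearest point projection on $\Gamma$. Consider the function which equals $\zeta$ on $\{D\le D_*\}$, equals $\xi\circ\pi$ on $\{D>D_*,\ \dist(\cdot,\Gamma)<2D^{1/3}\}$, and vanishes elsewhere. Let $\varphi$ be its mollification at scale $\theta$.

Near a point of $M_\pm$ with $h\le5D^{1/3}$, write $\lambda=\lambda_\pm$ and $v=v_\pm$, and let $z$ be half the difference of the distances from the two sheets. By \eqref{gap1} and elliptic estimates,
\begin{equation}\label{ridge}
\pm e^{\lambda h/2}(a_\pm-u)\to2v\cosh\lambda z\ \text{ in }C^2_{loc},\qquad e^{\lambda h/2}w\to2\lambda v|\sinh\lambda z|\ \text{ in }H^1_{loc}.
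\end{equation}

\emph{Step 1: the cost of $\varphi$.} Across $M_\pm$ the function $\xi\circ\pi$ jumps. Within distance $\theta$ of $M_\pm$, however, $|\nabla u|^2\le C\theta^2e^{-\lambda h}$ by \eqref{ridge}. So this jump costs at most $C\theta\int e^{-\lambda h}\xi^2$. The other jumps, and those with $h>D^{1/3}$, cost at most $C_\theta\cE$, by \eqref{decay}. Away from the jumps we use Jensen's inequality and Lemma \ref{far}. We obtain
\begin{equation}\label{cost}
\int|\nabla u|^2|\nabla\varphi|^2\le(\sigma+o(1))\cD+C\theta\int_{\Gamma\cap\{D>D_*/2\}}(J_++J_-)\xi^2+C_\theta\cE .
\end{equation}

\emph{Step 2: the gain in the gaps.} The map $\varphi w$ has a corner along $M_\pm$, which we round off. Let $\xi,\xi'$ be the values at the nearest points of the two sheets, and put
\[
\Theta=\chi\,(\xi+\xi')\,\lambda v\,e^{-\lambda h/2}\,(e^{-\lambda|z|}-\theta)^+ .
\]
The cutoff $\chi$ equals $1$ on $\{D\ge D_\eps,\ h\le2D^{1/3}\}$ and vanishes outside $\{D\ge D_\eps/2,\ h\le3D^{1/3}\}$. For $D<D_\eps$ we let it decay like $\exp((D-D_\eps)/\sqrt{D_\eps})$. Thus at each point either $|\nabla\chi|=o(\chi)$ or $(\chi+|\nabla\chi|)e^{-\lambda h}=o(\ee)$.

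Suppose first that $\xi,\xi',\chi$ are constant. By \eqref{ridge}, the quantity $2\cQ(\varphi w,\Theta)+\cQ(\Theta)$, per unit area of $M_\pm$, equals
\[
-2\lambda^3|v|^2e^{-\lambda h}(\xi+\xi')^2\,\chi\,\big(2-\chi+O(\theta)+o(1)\big).
\]
In general we use the Poincar\'e inequality on patches of bounded size. This adds an error $C_\theta e^{-\lambda h}(|\nabla\xi|^2+|\nabla\xi'|^2)$, whose integral is $o(1)\cD$. Each point of $M_\pm$ corresponds to two points of $\Gamma$. Hence $\cQ(\varphi w+\Theta)\ge0$, \eqref{SZ} and \eqref{cost} give
\begin{equation}\label{P0}
\int\cK\varphi^2+\frac\sigma4\int_{\Gamma\cap\{D>2D_\eps\}}\sum_\pm J_\pm(\xi+\xi^\pm)^2\le(1+C\theta)\sigma\cD+C_\theta\cE .
\end{equation}
Here the error $o(1)\int_{\{D\le D_*/2\}}\ee\,\zeta^2$ due to $\chi$ has been absorbed by means of \eqref{e1}.

\emph{Step 3: conclusion.} The Poincar\'e inequality along the sheets shows that the first term of $S$ contributes at most $C\int\cK\varphi^2+C(\cD+\cE)$ to $\int_\Gamma S\xi^2$. The term $\ee$, and the part of $\mm$ in $\{D\le2D_\eps\}$, are controlled by \eqref{e1} and by $\cE$. So \eqref{P0}, for one fixed choice of $\theta$ and $D_\eps$, gives \eqref{P2}.

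Finally, \eqref{KA} gives $\cK\ge(1-\theta)|g'(t)|^2|A|^2-o(1)S$ for $|t|\le1/\theta$ and $D>D_*$. In this region $\cK=o(1)$, so replacing $\varphi$ by $\xi\circ\pi$ costs only $o(1)(\cD+\cE)$. Now \eqref{P0} and \eqref{P2} imply \eqref{P1}.
\end{proof}

\section{Interaction between the sheets}\label{sec:inter}

In this section $n\le7$.

\begin{prop}\label{toda}
There is a constant $K$ with the following property. Let $\lambda=\lambda_\pm$, $h=h_\pm$, $M=M_\pm$ and $r\ge1$. Define $f$ by $f(0)=0$ and $1/f'(h)=\max\{4/(7\lambda),\,r-h/10\}$. If $R\ge C$ and $D(x_0)\le10R$, then
\[
\int_{M\cap B_R(x_0)\cap\{D\ge2Kh\}}\big(S+r^{-2}|\nabla h|^2\big)e^{-2f(h)}
\le C\int_{B_{4R}(x_0)}\big(D^{-3}e^{-cD/r}+\ee\big)\,dx+C_rR^{n-9}.
\]
Here $S$ on $M$ denotes the sum of its values at the two nearest points.
\end{prop}

\begin{proof}
Write $J=J_\pm$. Fix a small $\eps$, and then a large $K$. Let $\chi$ be a function of $D/h$ which vanishes for $D\le Kh$ and equals $1$ for $D\ge2Kh$. Let $\phi$ be a cutoff between $B_R(x_0)$ and $B_{2R}(x_0)$. On $M$ put $\psi=\chi\phi^5$, $\xi=e^{-f(h)}\psi$ and
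\[
I=\int_Mf'^2|\nabla h|^2\xi^2,\qquad E=\int_Me^{-2f}|\nabla\psi|^2+\int_{B_{4R}(x_0)}\big(D^{-3}e^{-cD/r}+\ee\big)\,dx .
\]
We transfer $\xi$ to the two sheets bounding each gap, and apply Theorem \ref{poinc} with $\zeta=0$. This gives
\begin{equation}\label{T1}
\int_MJ\xi^2\le(1+\eps)I+C_\eps E,\qquad\int_MS\xi^2\le C(I+E).
\end{equation}

On $M$ we have $h=t+t'$, where $t,t'$ are now the unsigned distances from the two sheets. The vector $\nabla(t+t')$ is tangent to $M$, and $D^2t\,\nabla t=0$. Hence $\Delta_Mh=\Delta t+\Delta t'+O(|\nabla h|^2/D)$. By Proposition \ref{linear}(b),
\begin{equation}\label{T2}
\Delta_Mh\le\frac J\lambda+\eps S+\frac CD|\nabla h|^2+\sum\Big(T\int_{\Gamma_y\cap B_T(y)}|A|^2-\frac h4|A(y)|^2\Big).
\end{equation}
The sum is over the two nearest points $y$. We have dropped the attraction from the neighbouring gaps, which has a favourable sign.

Multiply \eqref{T2} by $f'\xi^2$ and integrate by parts. Since $0\le f''\le f'^2/10$, the left-hand side gives at least $(\frac{19}{10}-\eps)I-C_\eps E$. Since $f'\le7\lambda/4$, by \eqref{T1} the first two terms on the right give at most $(\frac74+C\eps)I+C_\eps E$. The last sum gives at most $\eps(I+E)$. This follows from the Poincar\'e inequality for $\sqrt{f'}\,\xi$, because $h$ is large and $|A|$ is small when $K$ is large.

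For the remaining term, note that the segments joining $M$ to its nearest points are disjoint. So $h\,d\mathcal H^m|_M$ is dominated by the Lebesgue measure of the gaps. Where $f'D\ge1/\eps$, the term contributes at most $C\eps I$. Elsewhere $D\le Cr/\eps$ and $f'|\nabla h|^2/D\le C_\eps hD^{-3}$, so it contributes at most $C_\eps E$. Altogether
\[
I+\int_MS\xi^2\le CE .
\]

It remains to bound $E$. On the support of $\nabla\chi$ we have $h\simeq D$, $|\nabla\chi|\le C/h$ and $f\ge ch/r$. Hence $\int_Me^{-2f}|\nabla\chi|^2\phi^{10}\le C\int_{B_{4R}(x_0)}D^{-3}e^{-cD/r}dx$. The other contribution is $CR^{-2}\int_Me^{-2f}\chi^2\phi^8$. Where $e^{-\lambda h}\phi^2\ge C'R^{-2}$, with $C'$ large, it is absorbed by $\int_MS\xi^2$, because $e^{-\lambda h}\le CS$. Elsewhere $e^{-2f}\phi^8\le C_r(e^{-\lambda h}\phi^2)^{7/2}\le C_rR^{-7}$, and the area is at most $CR^n$.
\end{proof}

\begin{corollary}\label{curv}
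We have $S\le CD^{-11/10}$. Moreover, after enlarging $D_0$, the set $\cB=\{D\le D_0\}$ is not empty and $\delta:=\dist(\cdot,\cB)$ satisfies $D-D_0\le\delta\le CD$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{toda} with $r=1$ and $R=D(x_0)/10$. It bounds the integral of $e^{-9\lambda h/2}$ by $CD^{n-9}$. If $h\le C\log D$ at $x_0$, then $h$ varies by $O(1)$ within distance $\sqrt{D/\log D}$. Therefore $J_\pm^{9/2}\le CD^{-5}\log^3D$, and the first claim follows from Proposition \ref{linear}(a).

If the second claim fails, there are points $x_k$ with $\dist(x_k,\{D\le k\})>2kD(x_k)$. Starting from $y=x_k$, we move repeatedly to a point of $B_{kD(y)}(y)$ where $D<D(y)/2$, as long as there is one. We end at a point $y_k$ with $r_k=D(y_k)>k$ and $D\ge r_k/2$ in $B_{kr_k}(y_k)$. By the definition of $D$, some point of $\Gamma\cap B_{2r_k}(y_k)$ has $|A|\ge1/(2r_k)$.

Rescale the sheet through that point by $1/r_k$. Its curvature is bounded. Since $|H|+|\nabla H|\le Cr_k^{-11/10}$ before rescaling, its mean curvature tends to zero in $C^{1/20}$. So a subsequence converges in $C^2$, as pointed immersions, to a complete two-sided minimal hypersurface which is not flat. It is stable by \eqref{P1} with $\zeta=0$. This contradicts Theorem B.
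\end{proof}

Let $b(R)=|B_R\cap\{D\le2D_0\}|$, and let $\hat\rho=\min\{h_+,h_-,D/(4K)\}$ on $\Gamma\cap\{D>D_0\}$.

\begin{corollary}\label{cut}
For $r\ge D_0$ and $R\ge R(r)$,
\[
\int_{\Gamma\cap B_R\cap\{r\le\hat\rho\le2r\}}\big(S+r^{-2}|\nabla\hat\rho|^2\big)\le Cr^4\,b(10R)+C_rR^{-2}.
\]
\end{corollary}

\begin{proof}
The set $\cB\cap B_{9R}$ is covered by $Cb(10R)$ unit balls, and $\int_{\R^n}(1+|x|)^{-3}e^{-c|x|/r}dx\le Cr^4$. Also $f(h)\le C$ for $h\le5r$. So Proposition \ref{toda} and Corollary \ref{curv} bound the part where $\hat\rho=h_\pm$. The part where $\hat\rho=D/(4K)$ lies within distance $Cr$ of $\cB$. There the sheets are $cr$ apart, so their area is at most $Cr^mb(10R)$, and the integrand is at most $Cr^{-2}$.
\end{proof}

\section{Flat solutions}\label{sec:flat}

In this section $n\ge3$ is arbitrary. We keep the notation $\cB=\{D\le D_0\}$ and $\delta=\dist(\cdot,\cB)$. We say that $u$ is \emph{$\eps$-flat} in $B_r(y)$ if, for some unit vector $e$, it is near $a_\pm$ in $B_r(y)\cap\{\pm e\cdot(x-y)\ge\eps r\}$. Let $\eps(r)\le1$ be the infimum of the $\eps$ for which this holds for all $y\in\cT$.

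\begin{lemma}\label{flat}
If $\eps(r)\to0$ as $r\to\infty$, then $u$ is planar.
\end{lemma}

\begin{proof}
We claim that $\eps(r)\le Cr^{-1/2}$. If not, take $s_k$ with $\eps(s_k)^2s_k\to\infty$. Let $r_k$ maximize $\eps(r)\min\{r/s_k,s_k/r\}^{1/2}$ up to a factor $2$, and put $\eps_k=\eps(r_k)$. Then
\[
\eps_k^2r_k\to\infty,\qquad\eps_k\to0,\qquad\eps(r)\le2\eps_k\max\{r/r_k,r_k/r\}^{1/2}.
\]
Choose $y_k\in\cT$ such that $u$ is not $\eps_k/2$-flat in $B_{r_k}(y_k)$, and coordinates centred at $y_k$ in which it is $2\eps_k$-flat with $e=e_n$. Divide $x'$ by $r_k$ and $x_n$ by $\eps_kr_k$. The flatness directions at scales $r$ and $2r$ differ by at most $C(\eps(r)+\eps(2r))$. Summing over dyadic scales, we see that a subsequence of the rescaled sets $\cT$ converges to the graph of a locally $C^{1/2}$ function $f$, with $|f|\le C(1+|x'|)^{3/2}$.

Let a paraboloid $P$ touch $f$ strictly from above. Let $\mathfrak s$ be the signed distance from the graph of $\eps_kr_kP(\cdot/r_k)$, positive above it. Apply Lemma \ref{barrier} with $\epsilon=r_k^{-2}$, so that $L=o(\eps_kr_k)$. Then $\tau-\mathfrak s$ has a local minimum near the contact point, where
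\[
-\frac{\eps_k}{r_k}(\Delta P+o(1))=\Delta\mathfrak s\le Cr_k^{-2}.
\]
So $\Delta P\ge0$. By symmetry $f$ is harmonic, hence affine. Thus $u$ is $o(\eps_k)$-flat in $B_{r_k}(y_k)$, a contradiction.

By the claim, the flatness directions converge as $r\to\infty$ to a single vector $e$, uniformly for $y\in\cT$. Lemma \ref{slide} then applies to all $e'$ with $e'\cdot e>0$, so $u$ is planar.
\end{proof}

Let $V$ be the varifold of $\Gamma$ with weight $\chi(D)$, where $\chi$ increases from $0$ to $1$ on $[D_0,D_0+1]$. We use the same letter for its mass, and write $\|\partial V\|$ for the total variation of its first variation. Let $\omega_m$ be the volume of the unit ball of $\R^m$. By Proposition \ref{linear}(a),
\[
\mm':=\|\partial V\|+|A|^2V+\mathbf 1_{\{D\le2D_0\}}dx\le C\mm .
\]
For concentric balls and $r\ge C$ we have
\begin{equation}\label{var}
\mm'(B_r)\le Cr^{-2}\big(V(B_{20r})+r^m\big).
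\end{equation}
This is clear from $|A|\le C/D$ if $D>r^2/4$ at the centre. Otherwise it follows from \eqref{P2} with $\xi=\zeta$ a standard cutoff, together with \eqref{e2} and \eqref{SZ2}. Here we use the bound $\int_{B_r}|\nabla u|^2\le C(V(B_{4r/3})+r^m)$, which is a consequence of \eqref{decay}, \eqref{e2} and \eqref{SZ2}.

\begin{prop}\label{allard}
Let $r_k\to\infty$, and suppose that $\limsup_kr_k^{-m}V(B_{\theta r_k}(x_k))\le\omega_m\theta^m$ for all $\theta\in(0,1]$. Then every limit of $u(x_k+\cdot)$ belongs to $\cP$.
\end{prop}

\begin{proof}
For $y\in B_{r_k/4}(x_k)$ let $\vartheta(y,r)=V(B_r(y))/(\omega_mr^m)$. The monotonicity formula \cite{Si} and \eqref{var} give
\[
\vartheta(y,r)\le\vartheta(y,r')+C\int_r^{r'}(\vartheta(y,20t)+1)\,t^{-2}\,dt\qquad\text{for }C\le r\le r'\le r_k/40 .
\]
So $\vartheta$ is bounded in this range, and $\vartheta(y,r)\le\vartheta(y,r')+C/r$. By Corollary \ref{good}(b), it follows that $\vartheta(y,r)\ge1-o(1)$ for $y\in\cT$ as $r\to\infty$.

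Let now $y_k\in\cT$ and $t_k\to\infty$, with $|y_k-x_k|+t_k=o(r_k)$. Rescale $V$ and $\cT$ about $y_k$ by $1/t_k$. Any limit of $V$ is stationary. Its density ratio equals one, at every radius, about every point of the limit of $\cT$. Hence it is a cone about each point of its support, that is, a hyperplane of multiplicity one, say $\{x_n=0\}$. The sets $\cT$ converge to this hyperplane.

We check that the phases on its two sides are different. By \eqref{var}, the rescaled projection of $\{D\le D_0+1\}$ has locally measure $o(1)$. If the phases were equal, almost every other vertical line would cross $\Gamma$ equally often with $\nu\cdot e_n>0$ and with $\nu\cdot e_n<0$. Count the crossings with the weight $\chi(D)\tilde\chi(\nu\cdot e_n)$, where $\tilde\chi$ increases from $0$ to $1$ on $[\frac14,\frac12]$. The resulting functions of $x'$ would converge weakly to $\frac12$. But they are locally bounded in $BV$, by \eqref{var}, and are integer valued outside a set of measure $o(1)$. This is impossible.

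So $u$ is $o(1)$-flat in $B_{t_k}(y_k)$. By a diagonal argument, Lemma \ref{flat} applies to every nonconstant limit of $u(x_k+\cdot)$.
\end{proof}

\begin{corollary}\label{large}
For all $\Lambda,c_0>0$ there is $\eps>0$ with the following property. Let $y\in\Gamma$ and $r=\delta(y)\ge1/\eps$. Suppose that $\min\{D,h_+,h_-\}(y)\ge c_0r$, and that $|\nu(y)\cdot(x-y)|\le\eps r$ for all $x\in\Gamma\cap B_{100r}(y)$. Then $\mm(B_{100r}(y))\ge\Lambda r^{m-2}$.
\end{corollary}

\begin{proof}
Suppose not, along a sequence with $\eps\to0$. Rescale so that $y=0$, $r=1$ and $\nu(y)=e_n$. In $B_{100}$ we have $\|\partial V\|\to0$ and $\int|A|^2dV\le C\Lambda$. We first bound the mass of $V$.

Let $P(x')$ be a smooth function equal to $-2$ for $|x'|\le80$ and to $2$ for $|x'|\ge90$. Put $\phi=(\frac34-(\nu\cdot e_n)^2)^+$ and $X=(x_n-\eps P)^+\phi^2e_n$. Where $X\ne0$ we have $\Div_\Gamma X\ge\phi^2/8-C\eps^2|A|^2$. Hence $V(B_{80}\cap\{(\nu\cdot e_n)^2\le\frac12\})\to0$.

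Next take $X=\nabla\big((70^2-|x'|^2)^+\big)^p$. Given $c>0$, for $p$ large we have $\Div_\Gamma X\ge\big((70^2-|x'|^2)^+\big)^{p-2}$ wherever $(\nu\cdot e_n)^2\ge\frac12$ and $|x'|\ge c$. For small $c$ there is a single sheet over $\{|x'|<c\}$. So $V(B_{60})$ is bounded.

By the constancy theorem, $V$ converges in $B_{60}$ to a multiple of $\{x_n=0\}$. The multiplicity is one, because it is one near the origin. Proposition \ref{allard} then applies at points of $\cB$ nearest to $y$. This is a contradiction, since translates of $u$ centred on $\cB$ cannot converge to an element of $\cP$.
\end{proof}

\section{A geometric inequality for inscribed balls}\label{sec:balls}

Let again $n\le7$. We use a large constant $K_0$, then a small constant $\eta$, and finally a parameter $s\to\infty$, to which $o(1)$ refers. Put
\[
r_0=s^{1/10},\qquad r_1=s^{10},\qquad\epsilon=s^{-1000}.
\]
With $\tau$ as in Lemma \ref{barrier}, let $d_+(p)=\min_y(\tau(y)+|p-y|)$. Then
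\begin{equation}\label{dplus}
\dist(\cdot,\cT_+)-2L\le d_+\le\dist(\cdot,\cT_+)+C,\qquad L=O(\log s),
\end{equation}
and $|\tau(y)|\le L+C$ at each minimizer $y$. We define $d_-$ symmetrically. For $x\in\Gamma$ with $\hat\rho(x)>r_0$, the penalized inscribed radii are
\[
r_\pm(x)=\inf\{r\ge\sqrt{r_0}:\ d_\pm(x\pm r\nu)\le(1-\eta)r\}\in(0,\infty].
\]
We set $\mu_\pm=1/r_\pm$ and
\[
\frac1\rho=\max\Big\{\mu_++\mu_-,\ \frac{11}{10}\mu_+,\ \frac{11}{10}\mu_-,\ \frac1{K_0\delta}\Big\}.
\]
By \eqref{dplus} we have $r_\pm\ge\hat\rho/2$, and $r_\pm\le2h_\pm$ if $h_\pm\le cD$. Hence
\begin{equation}\label{comp}
c\hat\rho\le\rho\le CK_0\hat\rho .
\end{equation}

\begin{prop}\label{balls}
Given $\eps>0$ and $K_0$, let $\eta$ be small and $s$ large. On $\{r_0<\hat\rho<3r_1\}$ the function $\log\rho$ is locally semiconcave, and almost everywhere
\[
\Delta_\Gamma\log\rho+\frac34|\nabla\log\rho|^2\le(1+\eps)|A|^2+\mathcal R,
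\]
where, with $C$ independent of $K_0$,
\[
\mathcal R(x)=C\delta^{-2}\mathbf 1_{\{\rho=K_0\delta\}}+o(1)\Big(S(x)+\epsilon\,\mathbf 1_{\{\delta\le s^{100}\}}+\sum_\pm S(x^\pm)\mathbf 1_{\{\delta>s^{100},\ h_\pm\le30\rho\}}\Big).
\]
\end{prop}

\begin{proof}
We may assume $\eps\le1/200$. At a given point $x$ we construct a smooth function touching $1/\rho$ from below and satisfying the corresponding inequality. Its $C^2$ bounds will be locally uniform, which gives the semiconcavity. In Steps 1 and 2 the constants may depend on $K_0$. Let $k_i$ be the principal curvatures at $x$, and $e_i$ the principal directions.

\emph{Step 1: the penalized ball.} Let $\rho\le r\le11\rho$ and $r\le r_+$. Rescale so that $r=1$, $x=0$ and $\nu=e_n$. By \eqref{comp} and Proposition \ref{linear}(a), in a ball $B_c$ the set $\Gamma$ is a single graph. It is $o(1)$-close in $C^2$ to a minimal graph $f$ with $\|f\|_{C^4}\le C$, and $\cT$ is within $o(1)$ of it. The ball $B_{1-\eta-o(1)}(e_n)$ lies above the graph, so $f(x')\le|x'|^2/2+C|x'|^4+C\eta$. Evaluating at $\pm\eta^{1/4}e_i$ and adding, we get
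\begin{equation}\label{kappa}
rk_i\le1+C\eta^{1/2}.
\end{equation}

Suppose now that $r=r_+$. Let $y$ be a minimizer for $d_+$ at the centre $p=x+r\nu$, and put
\[
\nn=\frac{p-y}{|p-y|},\qquad\cos\alpha=\nn\cdot\nu,\qquad\beta=1-\eta-\cos\alpha .
\]
The point $y$ is within $o(1)$ of $\cT$, and its height is at least $\eta+|y'|^2/2-o(1)$. On the other hand, \eqref{kappa} gives $f(x')\le|x'|^2/2+\eta/2$ for $|x'|\le c\eta^{1/3}$. Hence $\alpha\ge c\eta^{1/3}$, and
\begin{equation}\label{beta}
\beta\ge c\eta^{2/3}.
\end{equation}

\emph{Step 2: one side.} We return to the original scale, with $r=r_+\le11\rho$. Lemma \ref{barrier}, with $\mathfrak s=-|p-\cdot|$, gives a level set $\Sigma$ of some $u_j$ through $y$. It has normal $\nn$ at $y$, and $\tau\le\tau(y)$ on it. Put $\mathsf h=(\Div\nu_j(y))^+$, $\kappa_i=rk_i$, $b_i=1-\kappa_i$ and $n_i=\nn\cdot e_i$. Let $\mathsf R$ be the reflection exchanging $\nu$ and $\nn$, so that
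\[
\mathsf Re_i=e_i+\frac{n_i}{1-\cos\alpha}(\nu-\nn).
\]
As $x$ moves on $\Gamma$, let $y$ move on $\Sigma$, linearly in normal coordinates. We take $\partial_iy=\mathsf Re_i$ if $b_i\ge0$, and $\partial_iy=-\mathsf Re_i$ if $b_i<0$. Since $\beta>0$, the equation
\begin{equation}\label{impl}
|x+r\nu(x)-y(x)|+z=(1-\eta)r,
\end{equation}
where $z$ is the value of $\tau$ at the original point $y$, defines a smooth function $r(x)$. This function touches $r_+$ from above.

Differentiating \eqref{impl} once gives $\partial_ir=b_iq_i$, with $q_i=n_i/\beta$. The component of $\partial_ip$ orthogonal to $\nn$ is then
\[
(\partial_ip)^\perp=b_i\,\mathsf Re_i+\frac{\eta\,\partial_ir}{1-\cos\alpha}\,(\nu-\nn\cos\alpha).
\]
Since $\mathsf Re_i\cdot\nu=n_i$, and writing $b_i^-=\max\{-b_i,0\}$, we obtain
\[
|(\partial_ip)^\perp-\partial_iy|^2\le(|b_i|-1)^2+4\eta(\partial_ir)^2=\kappa_i^2-4b_i^-+4\eta(\partial_ir)^2 .
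\]
Now we take the Laplacian of \eqref{impl}. Using $\Delta x=H\nu$ and $\Delta\nu=-|A|^2\nu-\nabla H$, we get
\[
\beta\Delta r\le-r|A|^2\cos\alpha-2\sum_ik_in_i\partial_ir+\sum_i\frac{|(\partial_ip)^\perp-\partial_iy|^2}{|p-y|}+|H|+\mathsf h+r\beta|q||\nabla H| .
\]
We have $1\le r/|p-y|\le1+2\eta$, and $\eta/\beta\le C\eta^{1/3}$ by \eqref{beta}. Therefore
\begin{equation}\label{one}
\begin{split}
r^3\Delta\frac1r=2|\nabla r|^2-r\Delta r\ge{}&-(1+C\eta^{1/3})|\kappa|^2+\sum_i\Big(2b_iq_i^2+\frac{4b_i^-}\beta\Big)\\
&-C\eta^{1/3}|\nabla r|^2-\frac r\beta(|H|+\mathsf h)-r^2|q||\nabla H| .
\end{split}
\end{equation}

If $b_i\ge0$, the $i$-th term of the sum is at least $2(\partial_ir)^2/(b_i+\eps)$. If $b_i<0$, we use $|q|^2\le2(\beta+\eta)/\beta^2$, together with \eqref{kappa} and \eqref{beta}. The $i$-th term is then at least $-4\eta b_i^-/\beta^2\ge-C\eta^{1/6}$, and $(\partial_ir)^2\le C\eta^{1/3}$. In this case $|\kappa|\ge1$, so both quantities are small multiples of $|\kappa|^2$.

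For the last term of \eqref{one} we use $|\nabla H|\le CS$ and $r^2|\nabla H|=o(1)$, from Proposition \ref{linear}. If $|\kappa|\ge\frac12$, the term is $o(1)|\kappa|^2$. Otherwise $|q|\le2|\nabla r|$, and the term is at most $\eta|\nabla r|^2+o(1)r^2S$ in absolute value. Denoting the barrier $1/r$ again by $\mu_+$, and arguing symmetrically on the other side, we conclude that
\begin{equation}\label{mu}
\Delta\mu_\pm\ge-(1+\eps)|A|^2\mu_\pm+(2-\eps)\sum_i\frac{(\partial_i\mu_\pm)^2}{(1+\eps)\mu_\pm\mp k_i}-o(1)(S+\mathsf h)\mu_\pm .
\end{equation}
The denominators are positive by \eqref{kappa}.

\emph{Step 3: the two sides together.} Let $\mu=1/\rho$. If $\mu=\mu_++\mu_-$ at $x$, then $r_\pm\le11\rho$. We add the two inequalities \eqref{mu} and use
\[
\frac{(\partial_i\mu_+)^2}{(1+\eps)\mu_+-k_i}+\frac{(\partial_i\mu_-)^2}{(1+\eps)\mu_-+k_i}\ge\frac{(\partial_i\mu)^2}{(1+\eps)\mu}.
\]
If $\mu=\frac{11}{10}\mu_+$, then $r_-\ge11\rho$. By \eqref{kappa} for the other side, $-k_i\le(1+\eps)\mu/11$, so the denominators for $\mu_+$ are again at most $(1+\eps)\mu$. The case $\mu=\frac{11}{10}\mu_-$ is symmetric. In these three cases
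\[
\Delta\log\mu\ge-(1+\eps)|A|^2+\tfrac34|\nabla\log\mu|^2-o(1)(S+\mathsf h).
\]
If $\rho=K_0\delta$, we use as a barrier the distance from a nearest point of $\cB$. This produces the first term of $\mathcal R$.

\emph{Step 4: the bound on $\mathsf h$.} By Lemma \ref{barrier} we always have $\mathsf h\le C\epsilon$. Suppose that $\delta(x)>s^{100}$ and $\mathsf h>0$. Then $|\tau(y)|\le C$, and $y$ is within bounded distance of a point $\bar y\in\Gamma$. Proposition \ref{linear}(a) gives $\mathsf h+|\nn-\nu(\bar y)|\le CS(\bar y)$. By \eqref{dplus}, $|p-\bar y|\le\dist(p,\Gamma)+C$. So $\bar y$ lies on the sheet next to that of $x$, and $h_+\le30\rho$.

In $B_{30\rho}(x)$ the sheets are parallel up to an angle $o(1/\rho)$, and $S=o(1/\rho)$ by Corollary \ref{curv}. Hence $|\bar y-x^+|\le C$, and $\mathsf h\le CS(x^+)$.
\end{proof}

\section{Proof of Theorem \ref{Tstable}}\label{sec:proof}

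Suppose that $u\notin\cP$. Then $\cB\ne\varnothing$, by Lemma \ref{far} and Corollary \ref{curv}. Fix $\eps=1/200$. We set $\rho=0$ and $\hat\rho=0$ wherever they have not been defined. Let
\[
\Phi(\rho)=\min\Big\{1,\Big(\frac{s+\sqrt s}{s+\rho}\Big)^{9/4}\Big\},\qquad
\Psi(\rho)=\Phi(\rho)^2\min\Big\{1,\sqrt{2\rho/s}\Big\},\qquad q=-\frac{\rho\Phi'}\Phi .
\]
Then $0\le q\le\frac94\min\{1,\rho/s\}$. The quantity $\frac34\Psi-\rho\Psi'$ equals $(\frac14+2q)\Psi$ for $\rho<s/2$, and $(\frac34+2q)\Psi$ for $\rho>s/2$. In both cases
\begin{equation}\label{margin}
\tfrac34\Psi-\rho\Psi'\ge1.03\,q^2\Phi^2+0.03\,\Psi .
\end{equation}

Let $\chi_0(\hat\rho)$ increase from $0$ to $1$ on $[r_0,2r_0]$, and let $\chi_1(\hat\rho)$ decrease from $1$ to $0$ on $[r_1,2r_1]$. Let $\zeta$ be a cutoff between $B_R$ and $B_{2R}$, with $R$ large depending on $s$. Put
\[
\xi=\Phi(\rho)\chi_1\zeta,\qquad\psi=\chi_0\chi_1\zeta,\qquad I=\int_\Gamma q^2\Phi^2|\nabla\log\rho|^2\psi^2 .
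\]
By \eqref{comp}, $\Phi(\rho)=1$ where $\hat\rho\le2r_0$. So Theorem \ref{poinc} applies with $D_*=r_0$, and
\[
\cD\le(1+\eps)I+C\int_\Gamma\Phi^2|\nabla(\chi_1\zeta)|^2 .
\]
Multiply the inequality of Proposition \ref{balls} by $\Psi(\rho)\psi^2$ and integrate by parts, as semiconcavity allows. By \eqref{margin} and Young's inequality,
\[
1.03\,I\le(1+\eps)\int_{\Gamma\cap\{D>r_0\}}|A|^2\xi^2+\int_\Gamma\Psi\mathcal R\psi^2+C\int_\Gamma\Psi|\nabla\psi|^2 .
\]
Since $(1+\eps)^3<1.02$, inequality \eqref{P1} lets us absorb the first term on the right. Then \eqref{P2} gives
\begin{equation}\label{main}
\int\xi^2d\mm\le C\Big(\cE+\int_\Gamma\Psi\zeta^2|\nabla\chi_0|^2+\int_\Gamma\Phi^2|\nabla(\chi_1\zeta)|^2+\int_\Gamma\Psi\mathcal R\psi^2\Big),
\end{equation}
with $C$ independent of $K_0$, $\eta$, $s$ and $R$.

For a large constant $C_*=C_*(K_0)$, define
\[
X(R)=\int_{B_R\cap\{\hat\rho\le C_*r_1\}}\Phi(\rho)^2\,d\mm .
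\]
Then $b(R)\le X(R)\le CR^n$. We estimate the terms of \eqref{main} in terms of $X=X(20R)$. Below we omit additive errors $C_sR^{-2}$.

\emph{The cutoffs.} By Corollary \ref{cut} and \eqref{comp}, the term with $\nabla\chi_0$ is at most
\[
C(K_0)(r_0/s)^{1/2}r_0^4X=C(K_0)s^{-1/20}X .
\]
In the same way, the term with $\nabla\chi_1$ and the difference $X(R)-\int_{B_R}\xi^2d\mm$ are at most
\[
C(K_0)(s/r_1)^{9/2}r_1^4X=C(K_0)s^{-1/2}X .
\]
On $\{\hat\rho\le2r_1\}$ we have $S\ge c_s>0$. So the terms with $\nabla\zeta$, including the one in $\cE$, are at most $C_sR^{-2}X$. The remaining part of $\cE$ is $o(1)X$, by Corollary \ref{curv}.

\emph{The small terms in $\mathcal R$.} The term $o(1)S(x)$ gives $o(1)X$. So does $o(1)S(x^\pm)$, because $x\mapsto x^\pm$ is bi-Lipschitz and $\hat\rho(x^\pm)\le30\rho(x)$. The term with $\epsilon$ gives at most $C\epsilon s^{100n}X=o(1)X$.

\emph{The first term in $\mathcal R$.} Let $\rho(x)=K_0\delta(x)$, so that $r_\pm(x)\ge K_0\delta(x)$. Then $h_\pm(x)\ge c_0\delta(x)$, with $c_0$ independent of $K_0$. Moreover, the two penalized balls of radius $K_0\delta$ confine $\Gamma\cap B_{100\delta}(x)$ to a slab of width $C(K_0^{-1}+\eta K_0+o(1))\delta$. Given $\Lambda$, we choose $K_0$ large and then $\eta$ small, so that Corollary \ref{large} applies at $x$.

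For dyadic $r$, let $Y_r$ be the set of such points in the support of $\psi$ with $r\le\delta\le2r$. It has area at most $Cr^m$ in each ball of radius $r$. Using a maximal $r$-separated subset of $Y_r$, we obtain
\[
\int_{Y_r}\Psi(\rho)\delta^{-2}\le\frac C\Lambda\,\Psi(K_0r)\,\mm\big(B_{3R}\cap\{\delta\le202r\}\big).
\]
On $\{\delta\le202r\}$ we have $\rho\le202K_0r$, and also $\hat\rho\le C_*r_1$ if $Y_r\ne\varnothing$. The sum of $\Psi(K_0r)$ over the dyadic $r$ with $202K_0r\ge\rho$ is at most $C\Phi(\rho)^2$. So the total contribution is at most $CX/\Lambda$, with $C$ independent of $K_0$.

Collecting these estimates, we find
\[
X(R)\le\big(C/\Lambda+o(1)+C_sR^{-2}\big)X(20R)+C_sR^{-2}.
\]
We choose $\Lambda$, $K_0$, $\eta$ and $s$, in this order, so that the bracket is at most $20^{-n-1}$ for all large $R$. Iterating and using $X(R)\le CR^n$, we get $X(R)\le2C_sR^{-2}$. Hence $b\equiv0$, which contradicts $\cB\ne\varnothing$. \qed

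\section{Monotone solutions}\label{sec:mon}

\begin{proof}[Proof of Theorem \ref{Tmon}]
A monotone solution is stable, since $\partial_nu$ is a positive solution of the cooperative linearized system; see \cite[Proposition 4.2]{Di} and \cite{FG}. So we may assume $n=8$. The limits $u^\pm$ of $u$ as $x_8\to\pm\infty$ are stable solutions in $\R^7$. By Theorem \ref{Tstable} they belong to $\cP$.

We first show, following \cite{AAC,JM}, that $u$ minimizes $\int\frac12|\nabla u|^2+F(u)$ in every ball, among maps into $Q$ with the same boundary values. A minimizer $v$ solves \eqref{system}, by the sign of $F_i$ on the faces of $Q$. If $u^-\le v\le u^+$, these inequalities are strict. Sliding $u(\cdot+te_8)$ from $t=\pm\infty$ to $t=0$ and using the strong maximum principle, we then get $v=u$.

The same argument shows that planar solutions are minimizers, and so are $a_\pm$ by (F2). Thus $u^\pm$ are minimizers. By (F1) we have $F(p\vee p')+F(p\wedge p')\le F(p)+F(p')$. Hence any minimizer $v$ may be replaced by $(v\vee u^-)\wedge u^+$, and $u$ is a minimizer. In particular its energy in $B_R$ is $O(R^7)$.

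Now let $R_k\to\infty$ and rescale by $1/R_k$. Along a subsequence, $\{u_1>0\}$ converges in $L^1_{loc}$ to a set $E$, and $V$ converges to a measure $V_\infty$. By \eqref{e2} and \eqref{SZ2}, $|B_R\cap\{D\le T\}|=O(R^6)$ for every $T$. Therefore $V_\infty\ge|D\mathbf 1_E|$. By Lemma \ref{far}, the limit of the normalized energy measures is at least $\sigma V_\infty$.

On the other hand, let $E'$ be a compact perturbation of $E$ in a ball. We compare $u$ with the usual recovery sequence for $E'$, built from $g$ and glued to $u$ in a thin shell; see \cite{Ba}. This bounds the limit energy in the ball by $\sigma$ times the perimeter of $E'$. It follows that $E$ minimizes the perimeter and that $V_\infty=|D\mathbf 1_E|$.

Moreover $\partial_8\mathbf 1_E\ge0$. It is classical that such a set in $\R^8$ is trivial or a half-space; see \cite{Gi,Sa}. Indeed, a tangent cone at infinity is smooth outside the origin, and the last component of its normal is a nonnegative Jacobi field. So the cone is flat or invariant along $e_8$, and in the latter case it is smooth, hence flat.

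Proposition \ref{allard} with $x_k=0$ now gives $u\in\cP$.
\end{proof}

\section{An application}\label{sec:appl}

Domain walls in a segregated mixture of two Bose--Einstein condensates are described by the Gross--Pitaevskii system
\begin{equation}\label{GP}
\begin{cases}
\Delta u=\alpha u(\alpha u^2+\beta v^2-1)+\gamma uv^2,\\
\Delta v=\beta v(\alpha u^2+\beta v^2-1)+\gamma u^2v,
\end{cases}
\qquad u,v>0,
\end{equation}
with constants $\alpha,\beta,\gamma>0$.

\begin{theorem}
Let $(u,v)$ solve \eqref{GP} in $\R^n$. Assume either that $n\le7$ and $(u,v)$ is stable, or that $n\le8$ and $\partial_nu>0>\partial_nv$. Then $u$ and $v$ are functions of $e\cdot x$, for the same $e\in S^{n-1}$.
\end{theorem}

\begin{proof}
The potential is $F=\frac14(\alpha u^2+\beta v^2-1)^2+\frac\gamma2u^2v^2$. Since $\Delta u\ge\alpha u(\alpha u^2-1)$, the Keller--Osserman bound gives $u\le\alpha^{-1/2}$. Likewise $v\le\beta^{-1/2}$.

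We use the unknowns $(u,-v)$, with $a_-=(0,-\beta^{-1/2})$ and $a_+=(\alpha^{-1/2},0)$. Then (F1) holds because $F_{uv}=2(\alpha\beta+\gamma)uv$, and (F2) is immediate. The other critical points are the origin, where the Hessian is negative definite, and an interior point. There the Hessian is indefinite, because $F$ is an indefinite quadratic polynomial in $(u^2,v^2)$. So (F3) holds, and Theorems \ref{Tstable} and \ref{Tmon} apply.
\end{proof}

The dimensions cannot be improved for \eqref{GP} either. If $\alpha=\beta=1$ and $\gamma=2$, every solution $w:\R^n\to(-1,1)$ of the Allen--Cahn equation gives the solution $(\frac{1+w}2,\frac{1-w}2)$, which is stable or monotone whenever $w$ is.

\begin{thebibliography}{99}

\bibitem{AAC} G. Alberti, L. Ambrosio and X. Cabr\'e, \emph{On a long-standing conjecture of E. De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property}, Acta Appl. Math. 65 (2001).

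\bibitem{AC} L. Ambrosio and X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000).

\bibitem{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

\bibitem{Ba} S. Baldo, \emph{Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

\bibitem{BHM} H. Berestycki, F. Hamel and R. Monneau, \emph{One-dimensional symmetry of bounded entire solutions of some elliptic equations}, Duke Math. J. 103 (2000).

\bibitem{Br} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015).

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon and J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

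\bibitem{CL} O. Chodosh and C. Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. 233 (2024).

\bibitem{CLMS} O. Chodosh, C. Li, P. Minter and D. Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem{DKW} M. del Pino, M. Kowalczyk and J. Wei, \emph{On De Giorgi's conjecture in dimension $N\ge9$}, Ann. of Math. 174 (2011).

\bibitem{Di} S. Dipierro, \emph{Geometric inequalities and symmetry results for elliptic systems}, Discrete Contin. Dyn. Syst. 33 (2013).

\bibitem{Fa1} A. Farina, \emph{Symmetry for solutions of semilinear elliptic equations in $\R^N$ and related conjectures}, Ricerche Mat. 48 (1999).

\bibitem{Fa2} A. Farina, \emph{Stable solutions of $-\Delta u=e^u$ on $\R^N$}, C. R. Math. Acad. Sci. Paris 345 (2007).

\bibitem{FSS} A. Farina, B. Sciunzi and N. Soave, \emph{Monotonicity and rigidity of solutions to some elliptic systems with uniform limits}, arXiv:1704.06430.

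\bibitem{FG} M. Fazly and N. Ghoussoub, \emph{De Giorgi type results for elliptic systems}, Calc. Var. Partial Differential Equations 47 (2013).

\bibitem{FM} P. C. Fife and J. B. McLeod, \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Rational Mech. Anal. 65 (1977).

\bibitem{FS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{GG} N. Ghoussoub and C. Gui, \emph{On a conjecture of De Giorgi and some related problems}, Math. Ann. 311 (1998).

\bibitem{Gi} E. Giusti, \emph{Minimal Surfaces and Functions of Bounded Variation}, Birkh\"auser, 1984.

\bibitem{HLW} H. Hong, H. Li and G. Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem{L1} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.

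\bibitem{L2} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, \emph{Sheeting property and rigidity for stable solutions to the Allen--Cahn equation}, arXiv:2610.08499.

\bibitem{Ma} L. Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem{OA} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint (2026), github.com/openai/math.

\bibitem{PW} F. Pacard and J. Wei, \emph{Stable solutions of the Allen--Cahn equation in dimension 8 and minimal cones}, J. Funct. Anal. 264 (2013).

\bibitem{Sa} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009).

\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{SZ} P. Sternberg and K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998).

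\bibitem{Wa} K. Wang, \emph{A new proof of Savin's theorem on Allen--Cahn equations}, J. Eur. Math. Soc. 19 (2017).

\bibitem{WW} K. Wang and J. Wei, \emph{Second order estimate on transition layers}, Adv. Math. 358 (2019).

\bibitem{WZ} L. Wu and C. Zhang, \emph{Phase transitions in two-component Bose--Einstein condensates with Rabi frequency (I): The De Giorgi conjecture for the local problem in $\R^3$}, arXiv:2509.19124.

\end{thebibliography}

\end{document}
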